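\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\M}{M^{\infty,1}}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Blow-up for defocusing cubic NLS in $\M$]{Finite time blow-up for the defocusing cubic Schr\"odinger equation in the modulation space $\M$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the defocusing cubic Schr\"odinger equation on $\R^n$, $n\geq 3$, is not globally well-posed in the modulation space $\M(\R^n)$. There are arbitrarily small almost periodic data whose solutions become unbounded at the origin in finite time, and data with finite lifespan are dense in the closure of the trigonometric polynomials. This includes the energy subcritical equation on $\R^3$, and contrasts with the recent proof of global well-posedness on the line.

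In the plane, we show that the $\M$ norm of the data gives no a priori bound on the amplitude of the solution.
\end{abstract}
\maketitle

\section{Introduction}

It has been known since the work of Ginibre and Velo \cite{GV} that the defocusing cubic Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_t u+\Delta u=|u|^2u,\qquad u(x,0)=u_0(x),\qquad x\in\R^n,
\end{equation}
has a global solution for every $u_0\in H^1(\R^n)$ when $n\leq 3$. The same holds for smooth periodic data \cite{Bo} and for finite energy perturbations of a constant state \cite{Ge}. In each case the reason is a finite conserved energy. In this paper we show that on $\R^3$ global existence fails for bounded data, within a space where the equation is locally well-posed.

The space is the modulation space $\M(\R^n)$; see Section 2 for its definition. The spaces $M^{p,1}$, $1\leq p\leq\infty$, are algebras on which $e^{it\Delta}$ is bounded \cite{BGOR}, and so \eqref{nls} is locally well-posed in all of them \cite{WZG,BO}. Bhimani and Ratnakumar \cite{BR} extended this local theory to real entire nonlinearities, and proved that only real analytic functions operate on $M^{p,1}$. These local theorems end with an alternative: either the solution is global, or its norm becomes unbounded in finite time. Which of the two occurs for the defocusing equation? The global problem in modulation spaces goes back to Ruzhansky, Sugimoto and Wang \cite{RSW}. The case $p=\infty$ is of special interest, because it imposes no decay.

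Let us recall what is known. Small data in $M^{2,1}(\R^n)$, $n\geq2$, give global solutions \cite{WH}. On the line, Dodson, Soffer and Spencer \cite{DSS} studied bounded data, Oh \cite{Oh} studied almost periodic data, and Klaus \cite{K1} proved global results for finite $p$. Recently Kotani, Wang, Xu and Zhang \cite{KWXZ} proved global well-posedness in the weighted space $M^{\infty,1}_5(\R)$, and Klaus \cite{K2} proved it in $\M(\R)$ itself. Both proofs use complete integrability. In higher dimensions there are local results for quasi-periodic data, see \cite{Sc,Xu}. The singular solutions of defocusing equations constructed in \cite{MRRS,BCGS} belong to the energy supercritical range, which for \eqref{nls} is $n\geq5$.

Let $\cA(\R^n)\subset\M(\R^n)$ be the algebra of sums $\sum_\xi c_\xi e^{i\xi\cdot x}$, with arbitrary frequencies $\xi\in\R^n$ and norm $\sum|c_\xi|<\infty$. Its closure in $\M(\R^n)$ is denoted by $\M_{ap}(\R^n)$, and consists of uniformly almost periodic functions. Our main result is the following.

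\begin{Theorem}\label{main}
Let $n\geq3$. There is a constant $C_n$ with the following property. Let $0<\eps\leq1$ and $T\geq C_n\eps^{-2}\log(2/\eps)$. Let $f$ be the initial value of a solution of \eqref{nls} in $C([0,T];\cA)$, for instance $f=0$ or any constant. Then, for every function $\psi:[0,T)\to[1,\infty)$, there is $u_0\in\M_{ap}(\R^n)$ with $\|u_0-f\|_{\M}\leq\eps$ whose solution belongs to $C([0,T);\M)$ and satisfies
$$\limsup_{t\uparrow T}\frac{|u(0,t)|}{\psi(t)}=\infty .$$
\end{Theorem}

\begin{Corollary}\label{dense}
For $n\geq3$, the data whose solutions have finite lifespan in $\M(\R^n)$ are dense in $\M_{ap}(\R^n)$.
\end{Corollary}

Thus the theorem of \cite{K2} has no analogue on $\R^3$, even for small data. The singularity is a nonlinear effect. In contrast with dispersive blow-up \cite{BPSS}, the free evolution of $u_0$ is bounded on bounded time intervals. In the plane our method gives a weaker conclusion.

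\begin{Theorem}\label{plane}
There is a constant $C_2$ such that, for $0<\eps\leq1$, $T\geq C_2\eps^{-2}\log(2/\eps)$ and every $N$, there is a smooth quasi-periodic $u_0$ with $\|u_0\|_{\M(\R^2)}\leq\eps$ whose solution exists on $[0,T]$ and satisfies $\sup_{\R^2\times[0,T]}|u|\geq N$.
\end{Theorem}

The mechanism is as follows. We complete a Fourier mode of size $a$ to a resonant rectangle by adding a driving wave and two signal waves, all of size $\delta$. The signals live in parallel sheets which fill a very small fraction of space, so they can grow without depleting the other two waves. A suitable phase modulation of the driver makes them grow like $e^{c\delta at}$, in a stable way. Repeating this inside the sheets gives arbitrarily large amplitudes, at a fixed cost in time and in norm. The frequencies needed depend on the amplitude to be reached, so this only proves Theorem \ref{plane}. When $n\geq3$ we can start again, at arbitrarily high frequency and with smaller cost, using rectangles parallel to the sheets. The new waves see only averages along the sheets. The resulting loss is fixed by earlier stages, and the unbounded gain absorbs it.

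Resonant rectangles are the basis of the energy transfer of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}. Our averaging lemma is a form of weakly nonlinear geometric optics in the Wiener algebra, as in Carles, Dumas and Sparber \cite{CDS}. The locking of an oscillator to a pump of varying frequency is known as parametric autoresonance, see Khain and Meerson \cite{KM}. Its stability has been studied with Lyapunov functions by Sultanov \cite{Su}. We prove the versions that we need.

\section{Modulation spaces and resonant systems}

Fix a nonzero Schwartz function $g$. The space $\M(\R^n)$ consists of the tempered distributions $f$ for which
$$\|f\|_{\M}=\int_{\R^n}\sup_{x}\big|\langle f,e^{i\xi\cdot(\cdot)}g(\cdot-x)\rangle\big|\,d\xi<\infty.$$
It is a Banach space, continuously embedded in the bounded continuous functions. It is invariant under conjugation, and its norm is invariant under translation and modulation. We use the standard estimates (see \cite{BGOR,BO,RSW})
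\begin{gather}
\|f_1f_2\|_{\M}\leq C\|f_1\|_{\M}\|f_2\|_{\M},\qquad
\|e^{it\Delta}f\|_{\M}\leq C(1+t^2)^{n/4}\|f\|_{\M},\label{alg}\\
\|f\|_{\M}\leq C\|f\|_{L^\infty}\quad\text{if $\widehat f$ is supported in a ball of radius $1$.}\label{band}
\end{gather}
Solutions of \eqref{nls} are understood through Duhamel's formula. By \eqref{alg} they are unique in $C([0,T];\M)$. If a solution exists on $[0,T]$, then so do the solutions with data in a ball around its initial value, and they depend smoothly on the data. The radius of the ball depends only on $T$ and on the norm of the solution.

\subsection{Resonant systems}
From now on $T\geq2$ is fixed. Our solutions involve many widely separated scales, and it is convenient to treat these at first as indeterminates.

Let $\mu_1\ll\dots\ll\mu_m$ be an ordered list of variables, possibly empty, and let $\K$ be the ring of real Laurent polynomials in them. A monomial other than $1$ is \emph{large} if the last variable occurring in it has a positive exponent, and \emph{small} otherwise. An element of $\K$ or $\K^n$ is \emph{finite} if it contains no large monomial, and \emph{infinitesimal} if it contains only small ones. We write $\equiv$ for equality modulo infinitesimals. For $\Omega\in\K$ with constant term $\Omega_0$, put
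$$E_t(\Omega)=e^{it\Omega_0}\ \text{ if $\Omega$ is finite},\qquad E_t(\Omega)=0\ \text{ otherwise}.$$

\begin{Definition}
Let $\Gamma$ be a countable subgroup of $\K^n$. A solution on $\Gamma$ is a function $c\in C^1([0,T];\ell^1(\Gamma))$ satisfying
\begin{equation}\label{res}
i\dot c_\xi=\sum_{\xi_1-\xi_2+\xi_3=\xi}E_t(\Omega)\,c_{\xi_1}\overline{c_{\xi_2}}c_{\xi_3},\qquad \Omega=2(\xi_1-\xi_2)\cdot(\xi_3-\xi_2).
\end{equation}
\end{Definition}

When there are no variables, \eqref{res} says exactly that
\begin{equation}\label{phys}
u(x,t)=\sum_\xi c_\xi(t)e^{i\xi\cdot x-it|\xi|^2}
\end{equation}
solves \eqref{nls}. The next lemma removes the variables one at a time, starting with the first. For $r$ outside a countable set, the substitution $\mu_1=r$ is injective on $\Gamma$. We use only such $r$, and identify $\Gamma$ with its image.

\begin{Lemma}\label{avg}
Let $c$ be a solution on $\Gamma$. For large $r$, the system obtained by setting $\mu_1=r$ has a solution $c^r$ with $c^r(0)=c(0)$, and $c^r\to c$ in $C([0,T];\ell^1)$ as $r\to\infty$.
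\end{Lemma}

\begin{proof}
Write $\Omega=\sum_M\omega_M(\mu_1)M$, where $M$ runs over the monomials in $\mu_2,\dots,\mu_m$. If $\omega_M\neq0$ for some large $M$, the coefficient $E_t(\Omega)$ vanishes in both systems for large $r$. Otherwise the new coefficient is $e^{it\omega_1(r)}$. Here $\omega_1(r)\to\Omega_0$ if $\Omega$ is finite, and $|\omega_1(r)|\to\infty$ if it is not.

Let $\mathcal N$ and $\mathcal N^r$ be the right-hand sides of the two systems. They are Lipschitz on bounded subsets of $\ell^1$, uniformly in $t$ and $r$. The compact set $c([0,T])$ can be approximated uniformly by truncation to finitely many frequencies. Hence, by the Riemann--Lebesgue lemma,
$$\sup_{t\leq T}\Big\|\int_0^t(\mathcal N^r-\mathcal N)(\tau,c(\tau))\,d\tau\Big\|_{\ell^1}\longrightarrow0 .$$
Gronwall's inequality gives both the existence of $c^r$ on $[0,T]$ and the convergence.
\end{proof}

\subsection{Local amplitudes}
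We call $\Gamma$ \emph{admissible} if
$$\Gamma=G_0\oplus\bigoplus_{l=1}^m\mu_lG_l\oplus Z,\qquad Z=\bigoplus_{l=1}^m\Z\theta_l,\qquad\theta_l=g_l/\mu_l,$$
where the $G_l$ are countable subgroups of $\R^n$ and $g_l\in\R^n\setminus\{0\}$. Then $Z$ is the set of infinitesimal elements of $\Gamma$. We write $G(\Gamma)=\bigcup_{l\geq0}G_l\setminus\{0\}$, and $k(\xi)\in\Z^m$ for the coordinates of the $Z$-component of $\xi$.

Let $\T=\R/2\pi\Z$. For $\sigma\in\Gamma$ and $z\in\T^m$, the \emph{local amplitude} and the \emph{potential} of a solution $c$ at $\sigma$ are
\begin{align}
A_\sigma(t,z)&=\sum_{\kappa\in Z}c_{\sigma+\kappa}(t)\,e^{ik(\kappa)\cdot z},\notag\\
V_\sigma(t,z)&=2\sum_{\kappa\in Z}\sum_{\xi\in\Gamma}E_t\big(2\kappa\cdot(\sigma-\xi)\big)\,c_{\xi+\kappa}(t)\overline{c_\xi(t)}\,e^{ik(\kappa)\cdot z}.\label{pot}
\end{align}
The potential is real, since the terms with indices $(\kappa,\xi)$ and $(-\kappa,\xi+\kappa)$ are conjugate. The \emph{pair} of $c$ at $\sigma$ is $(P,\Phi)$, where
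$$\Phi(t,z)=\int_0^tV_\sigma(\tau,z)\,d\tau,\qquad P=A_\sigma e^{i\Phi}.$$

We say that $c$ is \emph{smooth} if $\sum_\xi(1+|k(\xi)|)^q|c_\xi(0)|<\infty$ for every $q$. These sums then remain bounded on $[0,T]$. To see this, apply Gronwall's inequality with the weights $w=\min(1+|k|,R)^q$, which satisfy $w(\xi_1-\xi_2+\xi_3)\leq3^q\sum w(\xi_\nu)$, and let $R\to\infty$. So for smooth $c$ the functions $P$ and $\Phi$ belong to $C([0,T];C^\infty(\T^m))$.

Finally, for $d\in\ell^1(\Gamma)$ we put
$$\|d\|_*=\sum_{\sigma\in\Gamma/Z}\ \sup_z\Big|\sum_{\kappa\in Z}d_{\sigma+\kappa}e^{ik(\kappa)\cdot z}\Big|\leq\|d\|_{\ell^1}.$$
This norm does not change if $d$ is multiplied by a character of $\Gamma$, or extended by zero to a larger admissible group.

\begin{Lemma}\label{norm}
Let $\mathcal K\subset\ell^1(\Gamma)$ be compact and $\eps>0$. If all the variables are given sufficiently large real values, then for all $d\in\mathcal K$ and all characters $\chi$ of $\Gamma$,
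$$\Big\|\sum_\xi\chi(\xi)d_\xi e^{i\xi\cdot x}\Big\|_{\M}\leq C(\|d\|_*+\eps),$$
where $C$ depends only on $n$ and the window $g$.
\end{Lemma}

\begin{proof}
Truncate all $d\in\mathcal K$ to one finite set, with an error of at most $\eps$ in $\ell^1$. For large values of the variables, the frequencies of this set that belong to one coset of $Z$ lie in a ball of radius $1$. Apply \eqref{band} to each coset, and to each term of the error.
\end{proof}

\section{Amplification of a Fourier mode}

In this section we prove that a mode above a fixed threshold can be used to produce an arbitrarily large one. The threshold is
$$\Lambda(\eps)=C_*\eps^{-1}\log(2/\eps),$$
where $C_*$ is an absolute constant chosen in the proof of Proposition \ref{chain}. Throughout, $n\geq2$ and $\Pi\subset\R^n$ is a plane with orthonormal basis $e,e'$.

\begin{Theorem}\label{stage}
Let $c$ be a smooth solution on an admissible group $\Gamma$. Assume that every $g_l$ is orthogonal to $\Pi$, and that no vector of $G(\Gamma)$ is. Let $0<\eps\leq1$, $0\leq t'<t''\leq T-\eps$ and $\sigma\in\Gamma$ satisfy
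$$\int_{t'}^{t''}|A_\sigma(t,0)|\,dt\geq\Lambda(\eps).$$
Then for every $N$ we can add finitely many variables after $\mu_m$, and find an admissible group
$$\widetilde\Gamma=\Gamma\oplus K\oplus Z^*,\qquad K=\bigoplus_{l>m}\mu_lG_l,\qquad Z^*=\bigoplus_{l>m}\Z\theta_l,$$
a smooth solution $\tilde c$ on $\widetilde\Gamma$, a frequency $\tilde\sigma\in\widetilde\Gamma$ and $\omega\in[0,3\eps^2]$, such that the following hold, with $d=\tilde c-e^{-i\omega t}c$.
\begin{enumerate}
\item[(i)] For $l>m$, the vector $g_l$ is parallel to $e$, and no nonzero vector of $G_l$ is.
\item[(ii)] $\|d(t)\|_*\leq8\eps$ for $0\leq t\leq\max(0,t'-\eps)$.
\item[(iii)] $\|d(t)\|_{\ell^1(\Gamma\oplus Z^*)}\leq2\eps$ for $0\leq t\leq T$.
\item[(iv)] The restriction of $\tilde c$ to $\tilde\sigma+(\Gamma\oplus Z^*)$ is supported in $\tilde\sigma+(Z\oplus Z^*)$, and
$$\Big|\sum_{\kappa\in Z\oplus Z^*}\tilde c_{\tilde\sigma+\kappa}(t''+\eps)\Big|\geq N.$$
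\item[(v)] For some $\sigma^*\in\tilde\sigma+Z$, we have
$\displaystyle\int_{t''}^{t''+\eps}\Big|\sum_{\kappa\in Z^*}\tilde c_{\sigma^*+\kappa}(t)\Big|\,dt\geq N.$
\end{enumerate}
\end{Theorem}

Property (v) is what allows the theorem to be iterated. It says that the new mode is still large after an average over the old variable $z$.

The proof rests on an operation on pairs. Let $P$ and $\Phi$ be continuous on $[0,T]\times\T^m$, with $\Phi$ real. Let $0<\delta\leq1$, and let $\eta$ be measurable on $[0,T]$ with $|\eta|\leq\delta$. For each $z$, solve
\begin{equation}\label{ode}
i\dot s=3|s|^2s+2\eta(t)P(t,z)\bar s,\qquad s(0,z)=\delta .
\end{equation}
The solution exists on $[0,T]$ and never vanishes, because $|\partial_t\log|s||\leq2\delta|P|$. We define
\begin{equation}\label{oper}
\mathcal T_{\delta,\eta}(P,\Phi)=\Big(s\exp\Big(4i\int_0^t|s|^2\Big),\ \ \Phi+2\delta^2t+4\int_0^t|s|^2\Big).
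\end{equation}
By Gronwall's inequality, $\mathcal T_{\delta,\eta}$ is continuous for the uniform norm. We first show that iterating this operation gives unbounded growth, and then that the operation can be realised by solutions of \eqref{res}. We begin with a stability estimate.

\begin{Lemma}\label{lock}
There is an absolute constant $C_0\geq1$ with the following property. Let $0<\delta\leq1$ and $s_0,p_0\in\C$, with $|s_0|=\delta$ and $a=|p_0|\geq1/\delta$. There is a continuous $\eta$ on $[0,\delta]$ with $|\eta|=\delta$, such that the solutions $s(t;p)$ of
$$i\dot s=3|s|^2s+2\eta(t)\,p\,e^{i|p|^2t}\,\bar s,\qquad s(0)=s_0,$$
satisfy, for $0\leq t\leq\delta$ and $C_0a^2|p-p_0|\leq1$,
$$|s(t;p_0)|=\delta e^{\sqrt2\,\delta at},\qquad\Big|\frac{s(t;p)}{s(t;p_0)}-1\Big|\leq C_0a^2|p-p_0|.$$
\end{Lemma}

\begin{proof}
We take $\eta=\delta a^{-1}\overline{p_0}\,e^{-ia^2t+i\Psi}$ with $\Psi$ real. Write $p=\alpha e^{i\beta}p_0$ with $\alpha>0$, $|\beta|\leq\pi$, and $s=|s|e^{i\varphi}$. Put
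$$\tau=4\delta at\in[0,4a],\qquad \nu=\frac{|p|^2-a^2}{4\delta a},\qquad r=\frac{3|s|^2}{2\delta a},\qquad\vartheta=\Psi+\beta+\nu\tau-2\varphi .$$
With primes denoting derivatives in $\tau$, the equation becomes
$$r'=\alpha r\sin\vartheta,\qquad\vartheta'=\Psi'+\nu+r+\alpha\cos\vartheta .$$
Let $\gamma=1/\sqrt2$ and $R(\tau)=r(0)e^{\gamma\tau}$, so that $R(0)\leq3/2$. Define $\Psi$ by $\Psi'=\gamma-R$ and $\Psi(0)=3\pi/4+2\varphi(0)$. For $p=p_0$ the solution is $r=R$, $\vartheta=3\pi/4$, which proves the first assertion.

For general $p$ put $\Delta=a|p-p_0|$. Then $a\Delta\leq1/C_0$ and $|\alpha-1|+|\beta|+|\nu|=O(\Delta)$. All the implied constants in this proof are absolute. Choose $\vartheta_\alpha=3\pi/4+O(\Delta)$ with $\alpha\sin\vartheta_\alpha=\gamma$, and put $\gamma_\alpha=-\alpha\cos\vartheta_\alpha=\gamma+O(\Delta)$. The functions $x=\log(r/R)$ and $y=\vartheta-\vartheta_\alpha$ satisfy
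\begin{equation}\label{xy}
x'=-U'(y),\qquad y'=R(e^x-1)-\gamma y+O(y^2+\Delta),
\end{equation}
with $x(0)=0$ and $y(0)=O(\Delta)$, where
$$U(y)=\gamma_\alpha(1-\cos y)+\gamma(y-\sin y).$$
We work on the maximal interval on which $|x|+|y|\leq c_0$. Here $c_0$ is a small absolute constant, and $R_1$ below is a large one.

As long as $R\leq R_1$, we have $|x|'\leq|y|$ and $|y|'\leq2R|x|-|y|/2+C\Delta$ almost everywhere. So $J=|x|+4|y|$ satisfies $J'\leq8RJ+C\Delta$. The integral of $R$ over this range is at most $R_1/\gamma$, and hence $J=O(a\Delta)$ there.

For $R\geq R_1$, consider
$$L=R(e^x-1-x)+U(y)-\tfrac34\gamma xy,\qquad Q=Rx^2+\gamma_\alpha y^2 .$$
These two quantities are comparable. When we differentiate the first two terms of $L$, the products $R(e^x-1)U'(y)$ cancel. So \eqref{xy} gives
\begin{align*}
L'&=\tfrac12\gamma Rx^2-\gamma\gamma_\alpha y^2-\tfrac34\gamma(Rx^2-\gamma_\alpha y^2)+O\big((c_0+R_1^{-1/2})Q+\Delta Q^{1/2}\big)\\
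&=-\tfrac14\gamma Q+O\big((c_0+R_1^{-1/2})Q+\Delta Q^{1/2}\big),
\end{align*}
with implied constants independent of $c_0$ and $R_1$. We fix $c_0$ and $R_1$ so that $L'\leq-cL+C\Delta^2$ with $c>0$. Then $L=O(a^2\Delta^2)$.

Thus $|x|+|y|=O(a\Delta)$ in both ranges. If $C_0$ is large this is less than $c_0$, so the bound holds for all $t\leq\delta$. Finally
$$2\log\frac{s(t;p)}{s(t;p_0)}=x+i\big(\beta+\nu\tau-\vartheta+3\pi/4\big)=O(a\Delta),$$
and the lemma follows.
\end{proof}

\begin{Proposition}\label{chain}
Let $P,\Phi$ be as above, and Lipschitz in $z$ uniformly in $t$. Let $0<\eps\leq1$, $0\leq t'<t''\leq T-\eps$, and $\int_{t'}^{t''}|P(t,0)|\,dt\geq\Lambda(\eps)$. Put $\delta_q=2^{-q}\eps$ for $q\geq0$. There are functions $\eta_q$, vanishing on $(0,t')$ and with $|\eta_q|\leq\delta_q$, with the following property. If
$$(P_{-1},\Phi_{-1})=(P,\Phi),\qquad(P_q,\Phi_q)=\mathcal T_{\delta_q,\eta_q}(P_{q-1},\Phi_{q-1}),\qquad A_q=P_qe^{-i\Phi_q},$$
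and $\widehat{A_q}(t,k)$ are the Fourier coefficients in $z$, then as $q\to\infty$,
$$|A_q(t''+\eps,0)|\to\infty,\qquad\sup_{k\in\Z^m}\int_{t''}^{t''+\eps}|\widehat{A_q}(t,k)|\,dt\to\infty .$$
\end{Proposition}

\begin{proof}
Let $\tau_0=t''$, $\tau_q=\tau_{q-1}+\delta_q<t''+\eps$, $I_0=[t',t'']$ and $I_q=[\tau_{q-1},\tau_q]$. The function $\eta_q$ will be supported in $I_q$. Let $s_q$ be the corresponding solution of \eqref{ode}, and put $p_q(z)=P_q(\tau_q,z)$ and $a_q=|p_q(0)|$. Then $|s_q|$ is constant in time before and after $I_q$, and by \eqref{oper},
\begin{equation}\label{after}
P_q(t,z)=p_q(z)e^{i|p_q(z)|^2(t-\tau_q)}\quad(t\geq\tau_q),\qquad A_q=s_qe^{-i\Phi_{q-1}-2i\delta_q^2t}.
\end{equation}

For $q=0$, put $\rho(t)=\eps\exp\big(2\eps\int_{I_0\cap[0,t]}|P(\cdot,0)|\big)$. On $I_0$ choose $\eta_0$, of modulus at most $\eps$, with
$$\eta_0(t)P(t,0)=i\eps|P(t,0)|\exp\Big(-6i\int_0^t\rho^2\Big).$$
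Then $s_0(t,0)=\rho(t)\exp(-3i\int_0^t\rho^2)$, so $a_0\geq\eps e^{2\eps\Lambda(\eps)}$. Fix an absolute constant $a_*\geq2^8$ such that $a^{-1/8}\exp(a^{3/4})\geq\exp(\sqrt a)\geq a^2$ for $a\geq a_*$. We choose $C_*$ so that $a_0\geq a_*\delta_1^{-8}$.

Suppose that $a_{q-1}\geq a_*\delta_q^{-8}$. Since $s_q(\tau_{q-1},z)$ does not depend on $z$, by \eqref{after} we may choose $\eta_q$ on $I_q$ according to Lemma \ref{lock}, with $p_0$ there equal to $p_{q-1}(0)$. Then
\begin{equation}\label{tower}
a_q=\delta_q\exp(\sqrt2\,\delta_q^2a_{q-1})\geq\exp(\sqrt{a_{q-1}})\geq a_{q-1}^2\geq a_*\delta_{q+1}^{-8}.
\end{equation}
So the construction continues, and $|A_q(t''+\eps,0)|=a_q\to\infty$.

Let $|z|=\max|z_l|$. We claim that there are $L_q\geq1$, with $L_q\leq30C_0Ta_q^4L_{q-1}$ for $q\geq1$, such that
$$|p_q(z)-p_q(0)|+\sup_t|\Phi_q(t,z)-\Phi_q(t,0)|\leq L_q|z|\qquad\text{for }|z|\leq1/L_q .$$
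For $q=0$ this follows from the Lipschitz hypothesis. Given $L_{q-1}$, put $r_q=(10C_0a_{q-1}^2L_{q-1})^{-1}$. Lemma \ref{lock} gives
\begin{equation}\label{ratio}
\Big|\frac{s_q(t,z)}{s_q(t,0)}-1\Big|\leq\frac{|z|}{10r_q}\qquad(t\in I_q,\ |z|\leq r_q).
\end{equation}
Hence $\big||s_q(t,z)|^2-|s_q(t,0)|^2\big|\leq3a_q^2|z|/(10r_q)$ for all $t\in[0,T]$. By \eqref{oper} we may take $L_q=3Ta_q^3/r_q$, which proves the claim. By \eqref{tower}, $a_1\cdots a_q\leq a_q^2$ and $a_q\geq2^{2^q}$. So for large $q$ we have $L_q\leq a_q^9$ and $r_q\geq a_{q-1}^{-12}$.

By \eqref{after}, \eqref{ratio} and the claim, the real part of $A_q(t,z)/A_q(t,0)$ is at least $1/2$ for $t\in I_q$ and $|z|\leq r_q$. Test $A_q$ against the function $\prod_l(1-|z_l|/r_q)_+$. This function has mean $(r_q/2\pi)^m$, and its Fourier coefficients are nonnegative with sum $1$. We obtain
$$\sup_k\int_{I_q}|\widehat{A_q}(t,k)|\,dt\geq\frac12\Big(\frac{r_q}{2\pi}\Big)^m\int_{I_q}|s_q(t,0)|\,dt=\frac12\Big(\frac{r_q}{2\pi}\Big)^m\frac{a_q-\delta_q}{\sqrt2\,\delta_qa_{q-1}}.$$
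The right-hand side tends to infinity, since $a_q\geq\exp(\sqrt{a_{q-1}})$.
\end{proof}

Next we realise the operation $\mathcal T_{\delta,\eta}$ by a four-wave interaction.

\begin{Proposition}\label{real}
Let $c$ be a smooth solution on an admissible group $\Gamma$, with pair $(P,\Phi)$ at $\sigma$. Let $0\leq m_0\leq m$. Assume that $g_l\perp\Pi$ for $l\leq m_0$, and that no vector of $G(\Gamma)$ is orthogonal to $\Pi$. Let $0<\delta\leq1$, $|\eta|\leq\delta$ and $\eta=0$ on $(0,t')$. Insert two variables $h\ll\lambda$ directly after the first $m_0$ variables. Then there is an admissible group
$$\Gamma'=\Gamma\oplus\lambda G'\oplus\Z\theta'\oplus\Z\theta'',\qquad Z'=Z\oplus\Z\theta'\oplus\Z\theta'',$$
with $G'\subset\Pi$, $G'\cap\R e=\{0\}$, $\theta'\in\R e/\lambda$ and $\theta''=e/h$, and a frequency $\sigma'\in\Gamma'$, with the following property. For every $\varrho>0$ there is a smooth solution $c'$ on $\Gamma'$ such that, with $d=c'-e^{-2i\delta^2t}c$:
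\begin{enumerate}
\item[(a)] $\|d(t)\|_*\leq4\delta$ for $0\leq t\leq\max(0,t'-\delta)$;
\item[(b)] $\|d(t)\|_{\ell^1(\Gamma+Z')}\leq\delta$ for $0\leq t\leq T$;
\item[(c)] the restriction of $c'$ to $\sigma'+\Gamma+Z'$ is supported in $\sigma'+Z'$;
\item[(d)] the pair of $c'$ at $\sigma'$, with the two new torus variables set to zero, is uniformly within $\varrho$ of $\mathcal T_{\delta,\eta}(P,\Phi)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Choose a unit vector $v\in\Pi$ such that $v\cdot e'$ is irrational, and none of $v$, $w_+=v+e'$, $w_-=v-e'$ is orthogonal to a vector of $G(\Gamma)$. This excludes only countably many $v$, and it implies $v\cdot e\neq0$. The set $W=\{0,w_+,2v,w_-\}$ consists of the vertices of a rectangle, with diagonals $\{0,2v\}$ and $\{w_+,w_-\}$. Put
$$G'=\Z v+\Z e',\qquad\theta'=\frac{e}{2T(v\cdot e)\lambda},\qquad\sigma'=\sigma+\lambda w_+ .$$
We denote the torus variables dual to $\theta'$ and $\theta''$ by $X$ and $Y$. For each $l$, either $g_l\perp\Pi$ or $\lambda\ll\mu_l$. So for $\gamma\in\Gamma$,
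\begin{equation}\label{frozen}
\begin{aligned}
&\lambda w\cdot\gamma\equiv0&&\text{if }\gamma\in Z\text{ and }w\in\Pi,\\
&\lambda w\cdot\gamma\text{ is not finite}&&\text{if }\gamma\notin Z\text{ and }w\in W\setminus\{0\}.
\end{aligned}
\end{equation}

\smallskip\noindent\emph{Step 1: an invariant set of frequencies.}
Each $\xi\in\Gamma'$ can be written uniquely as
$$\xi=\sigma+\lambda w+\gamma+j\theta'+k\theta'',\qquad w\in G',\quad\gamma\in\Gamma,\quad j,k\in\Z .$$
Let $\Sigma$ consist of the frequencies of the following three kinds:
$$\begin{array}{ll}
\text{background:}& w=0,\quad k=0;\\
\text{driver:}& w=2v,\quad \gamma\in Z,\quad k=0;\\
\text{signal:}& w=w_\pm,\quad \gamma\in Z.
\end{array}$$
Let $\xi_1,\xi_2,\xi_3\in\Sigma$ and suppose that $\Omega$ is finite. We claim that $\xi_4=\xi_1-\xi_2+\xi_3\in\Sigma$. We have $\Omega=\sum_{\nu=1}^4(-1)^\nu|\xi_\nu-\sigma|^2$. The part of $\Omega/2$ containing positive powers of $\lambda$ is
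$$\lambda^2(w_1-w_2)\cdot(w_3-w_2)+\frac\lambda h\sum_\nu(-1)^\nu k_\nu\,w_\nu\cdot e+\lambda\sum_\nu(-1)^\nu w_\nu\cdot\gamma_\nu .$$
These three terms have no monomial in common. So the first two vanish and the third is finite.

The first term shows that either $w_2\in\{w_1,w_3\}$, or $\{w_1,w_3\}$ and $\{w_2,w_4\}$ are the two diagonals. In both cases $w_4\in W$. Next, for $\nu\leq3$ either $k_\nu=0$ or $w_\nu\cdot e=v\cdot e$. Since $\sum(-1)^\nu k_\nu=0$, the second sum equals $k_4(w_4-v)\cdot e$. Thus $k_4=0$ if $w_4\in\{0,2v\}$. Finally, by \eqref{frozen} the third term is $\equiv\lambda w_4\cdot\gamma_4$, and so $\gamma_4\in Z$ if $w_4\neq0$. This proves the claim. We look for $c'$ supported in $\Sigma$, which gives (c).

\smallskip\noindent\emph{Step 2: the form of the system.}
For four frequencies in $\Sigma$, the part of $\Omega$ that depends on the $k_\nu$ is infinitesimal. Indeed, $k_\nu\neq0$ only for signals, so this part is $\equiv2(\lambda/h)(v\cdot e)\sum(-1)^\nu k_\nu=0$.

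Let $B$ be the sequence of background and driver coefficients. Let $S_\pm(t,z,X,Y)$ be the local amplitudes at $\sigma+\lambda w_\pm$. We regard $S=(S_+,S_-)$ as a function of $Y$ with values in $A(\T^{m+1})^2$, where $A(\T^{m+1})\cong\ell^1$ is the Wiener algebra. Summing the Fourier series in $k$, we see that \eqref{res} on $\Sigma$ takes the form
\begin{equation}\label{coupled}
i\dot B=F_0(t,B)+\frac1{2\pi}\int_\T F_1(t,B,S(Y))\,dY,\qquad i\dot S(Y)=F_2(t,B,S(Y)).
\end{equation}
Here $F_0$ collects the terms with no signal factor, and $F_1(t,B,0)=F_2(t,B,0)=0$. The three maps are real-polynomial in $(B,S)$, with bounds independent of $t$.

\smallskip\noindent\emph{Step 3: the system without the integral.}
Let $D_0\in C^\infty(\T)$ have constant modulus $\delta$. Let $\zeta_1,\zeta_2\in C^\infty(\T;[0,1])$ equal $1$ at $0$, with $\zeta_1$ supported in $|X|\leq\delta/T$. Let $s(t,z,X,Y)$ solve
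\begin{equation}\label{seq}
i\dot s=3|s|^2s+2e^{i\delta^2t}D_0(X-t/T)P(t,z)\bar s,\qquad s|_{t=0}=\delta\zeta_1(X)\zeta_2(Y).
\end{equation}
We claim that \eqref{coupled}, with the integral omitted, is solved by the background $e^{-2i\delta^2t}c$, together with the driver and signals whose local amplitudes are
\begin{equation}\label{ansatz}
D=D_0(X)e^{-i\Phi-i\delta^2t},\qquad S_+=S_-=s\,e^{-i\Phi-2i\delta^2t}.
\end{equation}

To verify this we list the interactions found in Step 1. Those with all $w_\nu=0$ give the equation for $c$. If all $w_\nu$ are equal and nonzero, then $\Omega\equiv0$, and we get $|D|^2D$ or $|S_\pm|^2S_\pm$. Each remaining interaction occurs twice, by the symmetry between $\xi_1$ and $\xi_3$. Suppose first that $w_1=w_2\neq w_3$, and put $\kappa=\xi_1-\xi_2$.
\begin{itemize}
\item If $w_1=0$, then $\kappa\in Z$ by Step 1, and $\Omega\equiv2\kappa\cdot(\sigma-\xi_2)$ by \eqref{frozen}. These terms multiply $D$ and $S_\pm$ by $V_\sigma$.
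\item If $w_1=2v$, then $\Omega\equiv2\kappa\cdot(\xi_3-\sigma-2\lambda v)$, which does not involve $\xi_2$. The sum over $\xi_2$ is a Fourier coefficient of the constant $|D|^2$. These terms multiply the background and $S_\pm$ by $2\delta^2$.
\item If $w_1=w_\mp$ and $w_3=w_\pm$, then $\Omega\equiv\pm4\lambda e'\cdot\kappa\equiv0$. These terms multiply $S_\pm$ by $2|S_\mp|^2$.
\end{itemize}
The only other terms not belonging to $F_1$ have $(w_1,w_2,w_3)=(0,w_\mp,2v)$. There $\gamma_1\in Z$ by Step 1, and $j_1=0$, so $\Omega\equiv(j_2+j_4-2j_3)/T=-j_3/T$. This translates $D$ by $t/T$ in $X$. Thus the background equation holds, and the other equations read
\begin{align*}
i\dot D&=(V_\sigma+|D|^2)D,\\
i\dot S_\pm&=(V_\sigma+2\delta^2+|S_\pm|^2+2|S_\mp|^2)S_\pm+2e^{-2i\delta^2t}A_\sigma\,D(t,z,X-t/T)\,\overline{S_\mp}.
\end{align*}
They follow from \eqref{seq} and \eqref{ansatz} by substitution. The three cases in the list also evaluate \eqref{pot} at $\sigma'$:
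$$V_{\sigma'}=V_\sigma+2\delta^2+4|s|^2 .$$
Hence the pair at $\sigma'$ is given by formula \eqref{oper}, with $s$ as in \eqref{seq}.

\smallskip\noindent\emph{Step 4: the choice of $D_0$.}
Define $D_*\in L^\infty(\T)$ by $D_*(-t/T)=e^{-i\delta^2t}\eta(t)$ for $0\leq t\leq T$, and by zero elsewhere. Let $s_*$ solve \eqref{seq} with $D_*$ in place of $D_0$. At $X=Y=0$ it solves \eqref{ode}. By the support conditions on $\zeta_1$ and $\eta$, we have $|s_*|\leq\delta$ for $t\leq\max(0,t'-\delta)$.

Every point of a closed disc is the midpoint of two boundary points. By oscillating between these and smoothing the phase, we obtain $D_*$ as the weak-$*$ limit of a sequence of smooth functions $D_0$ of modulus $\delta$. The functions $P\overline{s_*}$ are bounded and equicontinuous in $t$, so along this sequence
$$\int_0^te^{i\delta^2\tau}(D_0-D_*)(X-\tau/T)\,P\,\overline{s_*}\,d\tau\longrightarrow0$$
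uniformly in $t,z,X$ and in the value $\zeta_2(Y)\in[0,1]$. By Gronwall's inequality, $s\to s_*$ with the same uniformity. We can therefore fix $D_0$, independently of $\zeta_2$, so that the functions of Step 3 satisfy (a) with $7\delta/2$ and (d) with $\varrho/2$. For them the norm in (b) is zero.

\smallskip\noindent\emph{Step 5: the choice of $\zeta_2$.}
The functions \eqref{ansatz} are smooth in $(z,X)$, and depend on $Y$ only through $\zeta_2(Y)\in[0,1]$. So they are bounded in $A(\T^{m+1})$, uniformly in $t$, $Y$ and $\zeta_2$. Moreover $S(Y)=0$ when $\zeta_2(Y)=0$. Thus the omitted integral is $O(|\operatorname{supp}\zeta_2|)$ in $\ell^1$.

Apply Gronwall's inequality in $\ell^1\times C(\T;A(\T^{m+1})^2)$. If $|\operatorname{supp}\zeta_2|$ is small, the full system \eqref{coupled} has a solution on $[0,T]$ with the same initial value, at distance $O(|\operatorname{supp}\zeta_2|)$ from that of Step 3. For this $B$, the solution $S(Y)$ of the second equation depends smoothly on its initial value, and hence on $Y$. Its Fourier coefficients in $(z,X,Y)$ are therefore absolutely summable, and we obtain a smooth solution $c'$ on $\Gamma'$.

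The quantities in (a), (b) and (d) are continuous for the norm just used. For the potential at $\sigma'$, this holds because it is the sum of a bounded quadratic expression in $B$ and of $2|S_+|^2+2|S_-|^2$. Taking the support of $\zeta_2$ small enough completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stage}]
Apply Proposition \ref{chain} to the pair of $c$ at $\sigma$, and fix $q$ for which both quantities in its conclusion exceed $N+1$. Now apply Proposition \ref{real} successively with $(\delta_0,\eta_0),\dots,(\delta_q,\eta_q)$, each time at the frequency $\sigma'$ produced by the previous step. We always take $m_0$ to be the original number of variables, so each new pair of variables precedes the pairs added before it. The hypotheses are preserved, because each $G'$ lies in $\Pi$.

Let $\tilde c$ and $\tilde\sigma$ be the final solution and frequency, and let $\omega=2(\delta_0^2+\dots+\delta_q^2)$. Property (i) holds by construction, and (ii) and (iii) follow by adding the estimates (a) and (b). The support statement in (iv) follows from (c) at the last step.

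The operations $\mathcal T$ are continuous and act pointwise in $z$. So if $\varrho$ is small at every step, the local amplitude of $\tilde c$ at $\tilde\sigma$, with all new torus variables set to zero, is uniformly within $1$ of $A_q$. Its value at $z=0$ is the sum in (iv), and its Fourier coefficients in $z$ are the sums in (v). This proves the theorem.
\end{proof}

\section{Applications to the nonlinear Schr\"odinger equation}

It suffices to prove Theorems \ref{main} and \ref{plane} with $C\eps$ in place of $\eps$ in the bound on the data, where $C$ is independent of $\eps$, $T$ and $f$, under the assumption
\begin{equation}\label{Tlarge}
T\geq2,\qquad (T-1)\eps/2\geq\Lambda(\eps/2).
\end{equation}

\subsection{The equation in the plane}

\begin{proof}[Proof of Theorem \ref{plane}]
Start with no variables, $\Gamma=\{0\}$ and $c_0=\eps e^{-i\eps^2t}$. Apply Theorem \ref{stage} with $\Pi=\R^2$, $t'=0$, $t''=T-1$, and $N+2$ in place of $N$. Give the variables successively large values, using Lemma \ref{avg}. We obtain a solution \eqref{phys} on $[0,T]$ whose coefficients are within $1$ of $\tilde c$ in $\ell^1$.

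Its initial value is a finite sum of products of plane waves and smooth periodic functions. By (ii) and Lemma \ref{norm}, its $\M$ norm is at most $C\eps$. Put $\tau=T-1+\eps$. Then
$$|u(2\tau\tilde\sigma+x,\tau)|=\Big|\sum_\xi c_\xi(\tau)e^{i(\xi-\tilde\sigma)\cdot x-i\tau|\xi-\tilde\sigma|^2}\Big|,$$
where $c_\xi$ now denotes the coefficients of $u$. The substitution is injective on $\widetilde\Gamma$. So by Kronecker's theorem the characters $\xi\mapsto e^{i\xi\cdot x}$ are dense among all characters of $\widetilde\Gamma$. Averaging over the characters that are trivial on $Z^*$, we get
$$\|u(\cdot,\tau)\|_{L^\infty}\geq\Big|\sum_{\kappa\in Z^*}\tilde c_{\tilde\sigma+\kappa}(\tau)e^{-i\tau|\kappa|^2}\Big|-1 .$$
By (iv) and dominated convergence, this is at least $N$ when the values of the variables are large.
\end{proof}

\subsection{Blow-up in dimension three and higher}

\begin{proof}[Proof of Theorem \ref{main}]
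We divide the proof into four steps.

\smallskip\noindent\emph{Step 1: a first mode.}
The solution with initial value $f$ gives a solution $c$ of \eqref{res} on the countable group $\Gamma_f\subset\R^n$ generated by the frequencies of $f$. Choose $w\neq0$ orthogonal to no nonzero vector of $\Gamma_f$, and introduce one variable $\mu$. Consider triples in $\Gamma_f\cup\{\mu w\}$ that contain $\mu w$. For these, $\Omega$ is finite only when $\xi_2\in\{\xi_1,\xi_3\}$. Hence we get a solution on $\Gamma_f\oplus\Z\mu w$ by taking $e^{-2i\eps^2t}c$ on $\Gamma_f$, and
$$\eps\exp\Big(-i\int_0^t\big(\eps^2+2\|c\|_{\ell^2}^2\big)\Big)$$
at $\mu w$. By Lemma \ref{avg}, there is a solution $c^0$ on a countable group $\Gamma^0\subset\R^n$, one of whose coefficients has modulus at least $\eps/2$ on $[0,T]$. Its initial value corresponds to $f$ plus a plane wave of amplitude $\eps$.

\smallskip\noindent\emph{Step 2: the induction.}
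Put $t_{-1}=0$ and $t_j=T-2^{-j}$ for $j\geq0$. For $j\geq1$ put
$$\eps_j=2^{-j}\eps,\qquad\tau_j=t_{j-1}+\eps_j\leq t_j,\qquad N_j=\Lambda(\eps_{j+1})+j\psi(\tau_j)+9 .$$
We construct smooth solutions $c^j$ on admissible groups $\Gamma^j$, and unit vectors $e_j$, such that:
\begin{enumerate}
\item[(H1)] all the vectors $g_l$ of $\Gamma^j$ are parallel to $e_j$, and no vector of $G(\Gamma^j)$ is;
\item[(H2)] some local amplitude $A$ of $c^j$ satisfies $\int_{t_{j-1}}^{t_j}|A(t,0)|\,dt\geq\Lambda(\eps_{j+1})$.
\end{enumerate}
For $j=0$ there are no variables. Then (H1) holds for all but countably many $e_0$, and (H2) holds by \eqref{Tlarge}.

Suppose that $c^{j-1}$ is given. Since $n\geq3$, the unit sphere of $e_{j-1}^\perp$ has positive dimension. By (H1), almost every point $e_j$ of this sphere is neither orthogonal nor parallel to any vector of $G(\Gamma^{j-1})$. Fix such an $e_j$, and a unit vector $e_j'$ orthogonal to $e_{j-1}$ and $e_j$. Theorem \ref{stage} applies with
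$$(e,e')=(e_j,e_j'),\qquad(t',t'')=(t_{j-2},t_{j-1}),$$
and with $\eps_j$, $N_j$. Denote its output by $\tilde c^j$, $\tilde\sigma_j$, $\omega_j$, $d^j$, and the group by $\Gamma^{j-1}\oplus K_j\oplus Z_j$. We set $Z_0=\{0\}$.

Now give real values successively to the variables of $\Gamma^{j-1}$, keeping the new variables formal. By Lemma \ref{avg}, $\tilde c^j$ becomes a solution $c^j$, and $c^{j-1}$ becomes a solution $b^{j-1}$ with no variables. Their initial values are unchanged. We take the values so large that
\begin{equation}\label{close}
\sup_{t\leq T}\big(\|c^j-\tilde c^j\|_{\ell^1}+\|b^{j-1}-c^{j-1}\|_{\ell^1}\big)\leq\eps_j .
\end{equation}
The group $\Gamma^j$ of $c^j$ is admissible, its part $G_0$ being the image of $\Gamma^{j-1}$.

For every nonzero $\gamma\in\Gamma^{j-1}$, the component of $\gamma$ orthogonal to $e_j$ is a nonzero vector of Laurent polynomials. By avoiding countably many values at each substitution, we keep all these components nonzero. Together with (i), this gives (H1). Property (H2) follows from (v) and \eqref{close}.

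We impose two more conditions on the variables introduced at stages $j-1$ and $j$. Their values are to be so large that Lemma \ref{norm} applies to $d^j([0,T])$ with $\eps_j$, and that
\begin{equation}\label{peak}
\Big|\sum_{\kappa\in Z_{j-1}\oplus Z_j}\tilde c^j_{\tilde\sigma_j+\kappa}(\tau_j)\,e^{-i\tau_j|\kappa|^2}\Big|\geq N_j-1 .
\end{equation}
The latter is possible by (iv) and dominated convergence. Both conditions are lower bounds, and they are known before any of these variables receives its value. So they are compatible with the induction.

\smallskip\noindent\emph{Step 3: passage to the limit.}
Every variable now has a value, and all the frequencies belong to the group
$$\Gamma^\infty=\Gamma^0\oplus\bigoplus_{j\geq1}(K_j\oplus Z_j)\subset\R^n.$$
Multiplication by a character $\chi$ of $\Gamma^\infty$ preserves \eqref{res}. Hence
$$u^{j,\chi}(x,t)=\sum_\xi\chi(\xi)\,b^j_\xi(t)\,e^{i\xi\cdot x-it|\xi|^2}$$
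solves \eqref{nls} in $C([0,T];\cA)$. By \eqref{close},
\begin{equation}\label{diff}
\|b^j-\tilde c^j\|_{\ell^1}\leq2\eps_j,\qquad\|b^j-e^{-i\omega_jt}b^{j-1}-d^j\|_{\ell^1}\leq3\eps_j .
\end{equation}
Property (ii), Lemma \ref{norm} and \eqref{alg} therefore give
$$\|u^{j,\chi}(t)-e^{-i\omega_jt}u^{j-1,\chi}(t)\|_{\M}\leq C(1+t^2)^{n/4}\eps_j\qquad\text{for }t\leq\max(0,t_{j-2}-\eps_j).$$
Both $\sum\eps_j$ and $\sum\omega_j$ converge. So $u^{j,\chi}$ converges in $C([0,t];\M)$ for every $t<T$, uniformly in $\chi$. By \eqref{alg}, the limit $u^\chi$ solves \eqref{nls} on $[0,T)$, and its initial value $u_0^\chi$ lies in $\M_{ap}$. If $\chi=1$ on $\Gamma^0$, then $\|u_0^\chi-f\|_{\M}\leq C\eps$. For each $t<T$, the value $u^\chi(0,t)$ depends continuously on $\chi$.

\smallskip\noindent\emph{Step 4: the singularity at the origin.}
Consider the characters $\chi$ that equal $1$ on $\Gamma^0$ and satisfy
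\begin{equation}\label{char}
\chi(\kappa)=e^{2i\tau_j\tilde\sigma_j\cdot\kappa}\qquad\text{for }\kappa\in Z_{j-1}\oplus Z_j,\quad j=2,4,6,\dots
\end{equation}
They are parametrised by their restrictions $\chi_l$ to the groups $K_l$, and thus by the compact group $\mathbb G=\prod_l\widehat{K_l}$.

Fix an even $j$ and arbitrary $\chi_1,\dots,\chi_{j-1}$. Let $\xi^*$ be the $K_j$-component of $\tilde\sigma_j$. For $q>j$, average $\overline{\chi_j(\xi^*)}\,u^{q,\chi}(0,\tau_j)$ over $\chi_j,\chi_{j+1},\dots$ with respect to Haar measure. This retains exactly the frequencies whose $K_j$-component is $\xi^*$ and whose $K_l$-components vanish for all $l>j$. By (iii) and \eqref{diff}, on this set $b^q(\tau_j)$ differs in $\ell^1$ from a unimodular multiple of $\tilde c^j(\tau_j)$ by at most
$$2\eps_j+\sum_{l>j}5\eps_l\leq7 .$$
By (iv), the restriction of $\tilde c^j$ to this set is supported in $\tilde\sigma_j+(Z_{j-1}\oplus Z_j)$. There \eqref{char} cancels the cross term in $\tau_j|\tilde\sigma_j+\kappa|^2$. So by \eqref{peak}, the average has modulus at least $N_j-8>j\psi(\tau_j)$. Letting $q\to\infty$, we get the same bound for $u^\chi$. Hence $|u^\chi(0,\tau_j)|>j\psi(\tau_j)$ for some choice of $\chi_j,\chi_{j+1},\dots$.

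It follows that for every $J$ the open set
$$\{\chi\in\mathbb G:\ |u^\chi(0,\tau_j)|>j\psi(\tau_j)\text{ for some }j\geq J\}$$
is dense in $\mathbb G$. By Baire's theorem some $\chi$ belongs to all these sets. Since $\tau_j\to T$, the solution $u=u^\chi$ has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
It is enough to approximate a trigonometric polynomial $f$. If its solution has finite lifespan, there is nothing to prove. Otherwise, by Theorem \ref{main}, it suffices to show that the solution $u$ belongs to $C([0,T];\cA)$ for every $T$.

Choosing a basis of the group generated by the frequencies of $f$, write $f(x)=F(Lx)$. Here $F$ is a trigonometric polynomial on some $\T^m$, and the homomorphism $L:\R^n\to\T^m$ has dense range. The map $z\mapsto f_z=F(z+L\,\cdot)$ is smooth from $\T^m$ to $\M$, and for a dense set of $z$ the function $f_z$ is a translate of $f$. By the stability recalled in Section 2, every $f_z$ has a solution $u_z$ on $[0,T]$, depending smoothly on $z$. Then $u(x,t)=U(Lx,t)$, where $U(z,t)=u_z(0,t)$ belongs to $C([0,T];C^\infty(\T^m))$. Hence $u\in C([0,T];\cA)$.
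\end{proof}

\noindent{\bf Some open questions.}

1. Can a single solution of \eqref{nls} blow up in $\M(\R^2)$? Theorem \ref{plane} does not decide this. By \cite{K2} and Theorem \ref{main}, the plane is the only remaining dimension.

2. Our construction gives no control on the derivatives of $u_0$, and it uses the absence of decay in an essential way. Is blow-up possible on $\R^3$ for data with all derivatives bounded, or for data in $M^{p,1}(\R^3)$ with $p<\infty$?

\end{document}
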